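\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{construct}[theo]{Construction}
\newcommand{\sm}{\setminus}
\newcommand{\sub}{\subseteq}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Alt}{\mathcal{A}}
\newcommand{\Rg}{\mathcal{R}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\nib}[1]{\medskip\noindent{\bf #1}}
\title{A Reed-type theorem for the strong chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The strong colouring conjecture is a multipartite form of the Hajnal--Szemer\'edi theorem in which the number of parts is unrestricted. It asserts that a graph of maximum degree $\Delta$ has strong chromatic number at most $2\Delta$, the value attained by $K_{\Delta,\Delta}$. We prove the upper bound $2\Delta-c(\Delta-\beta)+O(\Delta^{4/5})$, where $c>0$ is an absolute constant and $K_{\beta,\beta}$ is a largest balanced complete bipartite subgraph. This is best possible up to the value of $c$ and the error term. In particular, the strong chromatic number is close to $2\Delta$ if and only if $\beta$ is close to $\Delta$, and the conjecture holds for every graph with $\beta\le\Delta-C\Delta^{4/5}$, for an absolute constant $C$.
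\end{abstract}
\maketitle

\section{Introduction}

The Hajnal--Szemer\'edi theorem, in complementary form, says that a graph on $kn$ vertices with maximum degree less than $n$ can be partitioned into $n$ independent sets of size $k$. In its multipartite versions the vertices come divided into classes $V_1,\dots,V_k$ of size $n$, and each independent set must be a \emph{transversal}, that is, it must take one vertex from every class. A partition into independent transversals is called a \emph{strong colouring}. It is the same thing as a perfect $K_k$-packing of the $k$-partite complement. Keevash and Mycroft~\cite{KM} proved the corrected form of a conjecture of Fischer for $n$ large in terms of $k$: apart from one family of exceptions, a strong colouring exists if each vertex has at most $n/k$ neighbours in each other class.

This paper concerns the version in which $k$ is arbitrary and one bounds the maximum degree $\Delta$. The \emph{strong chromatic number} $\chi_s(G)$, studied first by Alon~\cite{A} and Fellows~\cite{Fe}, is the least $n$ such that, after adding fewer than $n$ isolated vertices to make the order of $G$ divisible by $n$, every partition into classes of size $n$ admits a strong colouring. The \emph{strong colouring conjecture} (see~\cite{ABZ}) states that $\chi_s(G)\le2\Delta$. Alon~\cite{A} proved a linear bound, which Haxell improved to $3\Delta-1$~\cite{H1} and then to $(11/4+o(1))\Delta$~\cite{H2}. Aharoni, Berger and Ziv~\cite{ABZ} proved the fractional version. The conjecture holds when $\Delta\ge|V(G)|/6$~\cite{AM}, and it holds asymptotically when $\Delta$ is linear in $|V(G)|$~\cite{LS}.

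The conjectured value comes from the following well-known example. Write $\beta(G)$ for the largest $s$ such that $K_{s,s}$ is a subgraph of $G$, not necessarily induced.

\begin{construct}\label{example}
Let $\beta=\beta(G)$ and $n<2\beta$. Put $\min(n,\beta)$ vertices from one side of a $K_{\beta,\beta}$ into $V_1$, and as many from the other side into $V_2$. No independent transversal contains two of these vertices, and there are more than $n$ of them. Hence $\chi_s(G)\ge2\beta(G)$.
\end{construct}

Our main result shows that nothing else can bring $\chi_s(G)$ close to $2\Delta$.

\begin{theo}\label{main}
There exist $c>0$ and $\Delta_0$ such that the following holds for $\Delta\ge\Delta_0$. Let $G$ be a graph with maximum degree at most $\Delta$ whose vertices are partitioned into classes of equal size
\[ n\ge 2\Delta-c\,(\Delta-\beta(G))+3\Delta^{4/5}. \]
Then $G$ has a strong colouring.
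\end{theo}

Together with Construction~\ref{example}, this gives
\[ c\,(\Delta-\beta(G))-O(\Delta^{4/5})\ \le\ 2\Delta-\chi_s(G)\ \le\ 2\,(\Delta-\beta(G)). \]
It is the analogue for strong colouring of Reed's theorem~\cite{R} that the chromatic number is at most a non-trivial convex combination of $\Delta+1$ and the clique number. We record three consequences.

\begin{coro}
Let $G$ have maximum degree $\Delta$, where $\Delta\to\infty$.
\begin{enumerate}[(i)]
\item $\chi_s(G)=(2-o(1))\Delta$ if and only if $\beta(G)=(1-o(1))\Delta$.
\item For an absolute constant $C$, if $\beta(G)\le\Delta-C\Delta^{4/5}$ then $\chi_s(G)<2\Delta$.
\item In all cases $\chi_s(G)\le2\Delta+O(\Delta^{4/5})$.
\end{enumerate}
\end{coro}

We do not settle the exact conjecture for the graphs excluded in (ii).

The closest earlier stability results concern a single independent transversal, for which classes of size $2\Delta$ suffice by a theorem of Haxell~\cite{H0}. Aharoni, Holzman, Howard and Spr\"ussel~\cite{AHHS} showed that $2\Delta-1$ suffices if $\Delta\ge3$ and there is no $K_{\Delta,\Delta}$. Haxell and Wdowinski~\cite{HW} showed that if the classes have size close to $2\Delta$ and there is no independent transversal, then some of the classes induce a graph close to a union of complete bipartite graphs. Both proofs are topological. Ours combines the polynomial method with the recent solution of the Koml\'os problem~\cite{GFL,KL}.

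Section~\ref{sec:poly} gives an algebraic criterion for strong colourability, and Section~\ref{sec:outline} explains how it will be used. Sections~\ref{sec:switch} to~\ref{sec:rest} carry out this plan, and Section~\ref{sec:end} deduces Theorem~\ref{main}.

\nib{Notation.} We write $N(v)$ and $d(v)$ for the neighbourhood and degree of $v$, with a subscript for the graph when needed. Multigraphs have no loops. From Section~\ref{sec:outline} onwards, asymptotic notation refers to a prime $p\to\infty$, and all implied constants are absolute. We use the Lov\'asz local lemma in the following form: if $m$ is large, and each bad event has probability $\exp(-m^{\Omega(1)})$ and shares independent random choices with only $m^{O(1)}$ others, then all the bad events can be avoided. The probability estimates always come from the Chernoff--Hoeffding bounds.

\section{Graph polynomials modulo a prime}\label{sec:poly}

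Fix an odd prime $p$. We use polynomials over $\F_p$ with one variable $x_v$ for each vertex $v$. The \emph{graph polynomial} of a multigraph $H$ is $P_H=\prod_{uv\in E(H)}(x_u-x_v)$, defined up to sign. For a set $S$ of vertices, $D_S$ denotes the graph polynomial of the clique on $S$.

For a vector $d=(d_v)$ of non-negative integers, let $\Pol_d$ be the space of polynomials having degree at most $d_v$ in $x_v$ for each $v$. The operator $\partial=\sum_v\partial/\partial x_v$ acts on $\Pol_d$ and kills all graph polynomials. We call $f$ \emph{$d$-null} if $f\in\partial\Pol_d$, and refer to the $d_v$ as \emph{formal degrees}. A multigraph $H$ is \emph{good} if $P_H$ is not $d$-null, where $d$ is the degree vector of $H$. Edgeless graphs are good, and isolated vertices do not affect goodness.

Graph polynomials were applied to colouring by Alon and Tarsi~\cite{AT}, and to strong colouring by Fleischner and Stiebitz~\cite{FS}. Null polynomials are an elementary stand-in for the negligible morphisms of modular $SL_2$ representation theory~\cite{GK}, and the operator $\Omega$ below is Cayley's $\Omega$-process. The use of $(p-1)!\ne0$ in Theorem~\ref{colour} has precedents in~\cite{BMZ,Gl}.

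\begin{lemma}\label{rules}
Let $f\in\Pol_d$, and let $u,v$ be distinct vertices. Obtain $d'$ from $d$ by increasing $d_u$ and $d_v$ by one.
\begin{enumerate}[(i)]
\item If $f$ is $d$-null then $(x_u-x_v)f$ is $d'$-null.
\item If $(x_u-x_v)f$ is $d'$-null and $d'_u+d'_v\le p-1$, then $f$ is $d$-null.
\item If $f$ is $d$-null, then it stays null when $x_u$ and $x_v$ are identified and the new variable is given formal degree $d_u+d_v$.
\item Suppose that $f$ is $d$-null and $d_w=a\ge|S|-1$ for all $w$ in a set $S$. Then
\[ \Alt_Sf:=D_S^{-1}\sum_{\pi\in\mathrm{Sym}(S)}\mathrm{sgn}(\pi)\,\pi f \]
is null, with the formal degrees on $S$ lowered to $a-|S|+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operations in (i), (iii) and (iv) are linear maps between the relevant spaces which commute with $\partial$. For (ii), write $x=x_u$, $y=x_v$, $a=d_u$ and $b=d_v$, and let $M$ denote multiplication by $x-y$. It is enough to find a left inverse of $M:\Pol_{a,b}\to\Pol_{a+1,b+1}$ which commutes with $\partial_x+\partial_y$. The operator
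\[ \Omega_{a,b}=b\,\partial_x-a\,\partial_y+(x-y)\partial_x\partial_y \]
commutes with $\partial_x+\partial_y$, and sends $x^iy^j$ to $i(b-j)x^{i-1}y^j-j(a-i)x^iy^{j-1}$. So it maps $\Pol_{a,b}$ to $\Pol_{a-1,b-1}$, and vanishes on $\Pol_{a,b}$ if $ab=0$. By the product rule,
\[ T_{a,b}:=\Omega_{a+1,b+1}M=(a+b+2)I+M\Omega_{a,b}\quad\text{on }\Pol_{a,b}. \]
Every non-zero eigenvalue of $M\Omega_{a,b}$ is an eigenvalue of $\Omega_{a,b}M=T_{a-1,b-1}$. By induction, every eigenvalue of $T_{a,b}$ has the form $(j+1)(a+b+2-j)$ with $0\le j\le\min(a,b)$. These are non-zero, since $a+b+2\le p-1$. Thus $T_{a,b}^{-1}\Omega_{a+1,b+1}$ is the required left inverse.
\end{proof}

Parts (i) and (ii) have the following consequence, which we call the \emph{edge rule}.

\begin{coro}\label{edge}
Subgraphs of good multigraphs are good. If $uv$ is an edge of $H$ with $d(u)+d(v)\le p-1$, and $H-uv$ is good, then $H$ is good.
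\end{coro}

\begin{theo}\label{colour}
Let $H$ be a good graph with maximum degree less than $p$. Then every partition of $V(H)$ into classes $V_1,\dots,V_k$ of size $p-1$ admits a strong colouring.
\end{theo}

\begin{proof}
We work with finite-dimensional modules over $\F_p[\partial]/(\partial^p)$, letting $\partial$ act on tensor products by the product rule. Recall that direct summands and extensions of free modules are free, that the tensor product of a free module with any module is free, and that $\ker\partial\sub\operatorname{im}\partial$ in a free module.

The ring $\Rg=\F_p[x]/(x^p)$, with $\partial=d/dx$, is a free module generated by $x^{p-1}$. For $a<p$ let $\Rg_a$ be the span of $1,\dots,x^a$. Multiplication gives a surjection
\[ \mu_a:\Rg_a\otimes(\Rg/\Rg_0)\to\Rg/\Rg_a. \]
Since multiplication maps $\Rg_a\otimes\Rg_0$ isomorphically onto $\Rg_a$, the kernel of $\mu_a$ is isomorphic to that of $\Rg_a\otimes\Rg\to\Rg$. The latter is a surjection between free modules, so the kernel is free. Let $d$ be the degree vector of $H$. Applying the maps $\mu_{d_v}$ one variable at a time, we see that
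\[ \mu:\Pol_d\otimes\bigotimes_v(\Rg/\Rg_0)\to\bigotimes_v(\Rg/\Rg_{d_v}) \]
also has free kernel.

Let $\omega=\prod_vx_v\cdot\prod_iD_{V_i}\in\bigotimes_v(\Rg/\Rg_0)$. On each class this is, up to sign, the antisymmetrisation of the basis $x,\dots,x^{p-1}$ of $\Rg/\Rg_0$. Let $\psi$ be the functional which takes the determinant with respect to this basis on each class. As $\partial$ has trace zero on $\Rg/\Rg_0$, we have $\partial\omega=0$ and $\psi\partial=0$. Also $\psi(\omega)=\pm((p-1)!)^k\ne0$. Since $H$ is good, there is a functional $\varphi$ on $\Pol_d$ with $\varphi\partial=0$ and $\varphi(P_H)\ne0$. The functional $\varphi\otimes\psi$ shows that $P_H\otimes\omega$ is not in the image of $\partial$, although it is killed by $\partial$. It therefore lies in no free submodule, and so $\mu(P_H\otimes\omega)\ne0$.

It follows that the polynomial $P_H\,\omega$ has a monomial with all exponents at most $p-1$. Hence the homogeneous polynomial $P_H\prod_iD_{V_i}$ has a monomial with all exponents at most $p-2$. By the Combinatorial Nullstellensatz~\cite{A2}, it is non-zero at some point with coordinates in $\F_p\sm\{0\}$. This point is a strong colouring.
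\end{proof}

\section{Outline of the proof}\label{sec:outline}

From now on $p$ is a sufficiently large prime, and
\[ \delta=p^{-0.735},\quad \kappa=\delta p=p^{0.265},\quad \gamma=p^{-0.01},\quad \eta=p^{-0.005},\quad \lambda=p^{-0.003}. \]
Theorem~\ref{main} will follow from the next statement by a suitable choice of $p$.

\begin{theo}\label{tech}
Let $\Delta\ge p^3$, and let $G$ be a graph with maximum degree at most $\Delta$ and $\beta(G)\le(1-\delta)\Delta$. Then every partition of $V(G)$ into classes of equal size $n\ge(2-10^{-5}\delta)\Delta$ admits a strong colouring.
\end{theo}

Let $n_0$ be the number of the form $2^i(p-1)$ in $[p^2,2p^2)$. Since $n_0=o(\delta\Delta)$, some multiple $n$ of $n_0$ lies between $(2-2\cdot10^{-5}\delta)\Delta$ and $(2-10^{-5}\delta)\Delta$. It is enough to treat this value of $n$. Indeed, if the classes are larger, then the result for an induced subgraph supplies an independent transversal, which we delete before repeating. So we fix this $n$, the graph $G$ and its classes $V_i$, and put $h=(p-1)\Delta/n$. Then
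\begin{equation}\label{eq:h}
(p-1)/2\le h\le p/2+10^{-5}\kappa.
\end{equation}

We shall partition $V(G)$ into \emph{rows}, each having $p-1$ vertices in every class, and show that each row induces a good graph. Degrees within a row will be $h+O(\sqrt p)$ at most. If they were all below $p/2$, the edge rule would delete every edge and we would be done. However, $h$ itself exceeds $p/2$, so the edge rule may apply to no edge at all. The main new tool, in Section~\ref{sec:switch}, is a way to get started. Antisymmetrising a set of neighbours of a vertex $z$ lowers their formal degrees, and this permits us to delete their edges to $z$. To recover a graph polynomial afterwards, we need these neighbours to have different neighbourhoods. This is where the bound on $\beta(G)$ enters. Once a few edges have gone, the edge rule takes over.

In Section~\ref{sec:decomp} we decompose $G$ into dense pieces, vertices of low degree, and a core in which neighbourhoods differ substantially. In Section~\ref{sec:split} we find rows which inherit this structure. Errors of order $\sqrt p$ are too large for us, so we also arrange much smaller errors in the degrees of two sparse sets of vertices. Sections~\ref{sec:pieces} and~\ref{sec:rest} prove that the rows are good.

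\section{Switches}\label{sec:switch}

A \emph{switch system} in a graph $H$ consists of a family of disjoint ordered sets of vertices, called \emph{switches}, whose members are said to be \emph{frozen}. In addition, each frozen vertex $u$ has a possibly empty set $W(u)$ of unfrozen non-neighbours, called its \emph{targets}. For $u\ne u'$ we require $W(u)$ and $W(u')$ to be disjoint if $u,u'$ lie in the same switch, and to be equal or disjoint otherwise.

Given a switch $S=(u_1,\dots,u_s)$, let $r_i$ be the number of $j>i$ for which $u_i$ has a neighbour in $W(u_j)$. The \emph{weight} of $S$ is
\[ \wt(S)=\max_i\,\bigl(d(u_i)-r_i-i+1\bigr). \]
A \emph{move} is one of the following operations, where degrees and weights refer to the current graph.
\begin{enumerate}[({M}1)]
\item Delete an edge $vw$ between unfrozen vertices with $d(v)+d(w)\le p-1$.
\item If an unfrozen vertex $z$ is adjacent to all of a switch $S$, and $d(z)+\wt(S)\le p-1$, then delete all edges between $z$ and $S$.
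\end{enumerate}
In (M2) the vertex $z$ cannot be a target of a member of $S$. So moves never change the numbers $r_i$, and (M2) lowers $\wt(S)$ by exactly one.

The \emph{cell} of a frozen vertex $u$ is $\{u\}$ if $W(u)=\emptyset$, and $W(u)\cup\{u':W(u')=W(u)\}$ otherwise. Distinct cells are disjoint. The \emph{load} of a cell is the sum of $d(w)$ over its targets $w$, plus the sum of $\wt(S_u)+|S_u|$ over its frozen vertices $u$, where $S_u$ is the switch containing $u$.

\begin{lemma}\label{switch}
Suppose that $J$ is obtained from $H$ by a sequence of moves, and that in $J$ every cell is independent and has load at most $p-2$. Form the multigraph $J^*$ from $J$ by identifying each cell to a single vertex. If $J^*$ is good then $H$ is good.
\end{lemma}

\begin{proof}
Suppose that $H$ is not good. For each frozen vertex $u$ add a new vertex $u^*$. For each switch $S=(u_1,\dots,u_s)$ and each $i<j$ such that $u_i$ has no neighbour in $W(u_j)$, add the edge $u_iu_j^*$. Now $u_i$ has degree $d_H(u_i)+s-i-r_i\le\wt_H(S)+s-1$. Add pendant edges to new vertices so that equality holds. Call the resulting graph $H^+$, and obtain $J^+$ by adding the same edges to $J$.

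Let $\Alt$ be the product of the commuting operators $\Alt_S$ over all switches. By Lemma~\ref{rules}(i) and (iv), $\Alt P_{H^+}$ is null, where the vertices of a switch $S$ have formal degree $\wt_H(S)$ and all other vertices have their degrees in $H^+$. The edges deleted by a move give a factor of the graph polynomial which is symmetric in each switch. This factor can be taken outside $\Alt$, and then cancelled one edge at a time by Lemma~\ref{rules}(ii). Hence $\Alt P_{J^+}$ is null, with formal degree $\wt_J(S)$ on each switch $S$ and the degrees of $J^+$ elsewhere.

Now add each $u^*$ to the cell of $u$, and identify the variables in each cell. The result is null by Lemma~\ref{rules}(iii). The denominators $D_S$ remain non-zero, as the members of $S$ lie in different cells. Consider a term of the numerator in which some switch undergoes a permutation $\pi\ne\mathrm{id}$. Then $\pi(u_i)=u_j$ for some $i<j$. In $J^+$ the vertex $u_i$ has a neighbour $w\in W(u_j)\cup\{u_j^*\}$, so the term has the factor $x_{u_j}-x_w$, which has become zero.

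Thus only the identity term survives. For each switch and each $i<j$, we cancel one edge from $u_i$ to $W(u_j)\cup\{u_j^*\}$ against the corresponding factor of $D_S$. This removes all edges at the vertices $u^*$. What remains is $\pm P_{J'}$, where $J'$ consists of a subgraph of $J^*$ and the pendant edges. Each frozen vertex $u$ accounts for $|S_u|-1$ cancelled edges at its cell, so the formal degrees are exactly the degrees of $J'$. Therefore $J'$ is not good. The degree of a cell in $J'$ is at most its load, so the edge rule deletes the pendant edges. Hence a subgraph of $J^*$ is not good, and neither is $J^*$.
\end{proof}

\section{Decomposing the graph}\label{sec:decomp}

A \emph{near-clique} is a non-empty set $Q$ of at most $\Delta$ vertices, each of which has at least $(1-8\eta)\Delta$ neighbours in $Q$. A \emph{loose pair} consists of disjoint sets $A,B$ of size at most $\Delta$, such that every vertex of either set has at least $(1-8\eta)\Delta$ neighbours in the other, and there are at least $\lambda\Delta/4$ disjoint non-edges between $A$ and $B$. We take $G$ apart in three steps.
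\begin{enumerate}[(1)]
\item Remove a maximal vertex-disjoint family of near-cliques and loose pairs.
\item While the remaining graph has a complete bipartite subgraph with non-empty sides $A,B$ and $|A|+|B|\ge(2-\lambda)\Delta$, remove one with $|A|+|B|$ maximum. We call $(A,B)$ a \emph{block}, and name its sides so that $|B|\le\beta(G)\le(1-\delta)\Delta$. Both sides have size between $(1-\lambda)\Delta$ and $\Delta$.
\item While the remaining graph has a vertex $v$ of degree at most $(1-\gamma)\Delta$, remove it. We call $v$ \emph{light}, and write $N^+(v)$ for its neighbourhood at the time of removal.
\end{enumerate}
The structures removed in (1) and (2) are the \emph{pieces}. The graph $G'$ left at the end is the \emph{core}. Write $N'$ for neighbourhoods in $G'$. For adjacent $z,u$ in $G'$, put
\[ F(z,u)=\{u'\in N'(z):|N'(u)\sm N'(u')|\ge\gamma\Delta\}. \]

\begin{lemma}\label{core}
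We have $|F(z,u)|\ge\gamma\Delta$ for all adjacent $z,u$ in $G'$.
\end{lemma}

\begin{proof}
Suppose not. Then at most $2\gamma\Delta^2=2\eta^2\Delta^2$ of the pairs in $N'(z)\times N'(u)$ fail to be edges. Let $A\sub N'(z)$ and $B\sub N'(u)$ consist of the vertices adjacent to all but at most $\eta\Delta$ members of the other neighbourhood. Then $|A|,|B|\ge(1-3\eta)\Delta$, and every vertex of $A$ or $B$ has at least $(1-4\eta)\Delta$ neighbours in the other set. If $A\cap B\ne\emptyset$ then $A\cap B$ is a near-clique, contrary to (1). So $A$ and $B$ are disjoint. They do not form a loose pair, so a maximal family of disjoint non-edges between them has size less than $\lambda\Delta/4$. Deleting its vertices leaves a complete bipartite graph on at least $(2-6\eta-\lambda/2)\Delta\ge(2-\lambda)\Delta$ vertices, contrary to (2).
\end{proof}

The \emph{fringe} of a block $(A,B)$ is the set $C$ of vertices outside $B$ having at least $2\Delta/3$ neighbours in $A$. Counting edges gives $|C|\le2\lambda\Delta$. By the degree bound, fringes are disjoint from each other and from all pieces. Every $C'\sub C$ has at least $|C'|$ vertices of $A$ which are not adjacent to all of $C'$. Otherwise, deleting these from $A$ and adding $C'$ to $B$ would contradict the choice of the block. By Hall's theorem, $C$ can be matched into $A$ by disjoint non-edges. We call the block \emph{rich} if $|C|\ge\delta\Delta/10$, and \emph{poor} otherwise.

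Take these non-edges for every rich block, and $\lceil\lambda\Delta/4\rceil$ disjoint non-edges between the sides of every loose pair. Retain each independently with probability $1/10$. We call the retained pairs \emph{links}, and write $L$ for the set of their vertices. By the local lemma, we may assume that every loose pair has at least $\lambda\Delta/80$ links, every rich block has at least $\delta\Delta/200$ links, and $|V_i\cap L|\le n/5$ for all $i$.

\section{Splitting into rows}\label{sec:split}

We need the following theorem of Guo, Fang and Lu, which confirms a conjecture of Koml\'os. An elementary proof was given by Karingula and Lovett~\cite{KL}.

\begin{theo}[\cite{GFL}]\label{komlos}
There is an absolute constant $K$ such that, for any finite family of real vectors $a_j$ of Euclidean norm at most $1$, there are signs $\varepsilon_j\in\{-1,1\}$ with $\|\sum_j\varepsilon_ja_j\|_\infty\le K$.
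\end{theo}

A \emph{row of width $m$} is a set which has $m$ vertices in each class and contains both or neither of the vertices of each link. The sets that we wish to split evenly are called \emph{tests}. Each test has up to two \emph{owners}, as follows.
\begin{itemize}
\item No owner: each near-clique, each side of a loose pair or block, each fringe, and the intersection of $L$ with each side and each class.
\item Owner $v$: the set $N(v)$, its intersections with $V(G')$, with each near-clique and with each side, and also $N^+(v)$ if $v$ is light.
\item Two owners: $N'(u)\cap N'(u')$, owned by $u$ and $u'$, and $F(z,u)$, owned by $z$ and $u$.
\end{itemize}
A test is \emph{live} in a row if all its owners belong to that row.

\begin{lemma}\label{split}
There are disjoint sets $X,Y\sub V(G)$, and a partition of $V(G)$ into rows of width $p-1$, such that every row $U$ has the following properties.
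\begin{enumerate}[({R}1)]
\item Every test $T$ with no owner satisfies $|T\cap U|=h|T|/\Delta+O(p^{0.26})$.
\item For every live test $T$ with at most one owner, the sizes of $T\cap U$, $T\cap X\cap U$ and $T\cap Y\cap U$ are within $O(p^{0.5})$ of $h|T|/\Delta$, $p^{-0.4}h|T|/\Delta$ and $p^{-0.48}h|T|/\Delta$ respectively.
\item In $G[U]$, vertices of $X$ have degree at most $h+O(p^{0.3})$, and vertices of $Y$ have degree at most $h+O(p^{0.26})$.
\item If $z\in Y\cap U$ and $u\in X\cap U$ are adjacent in $G'$, then $\Omega(p^{0.59})$ vertices $u'\in N'(z)\cap X\cap U$ satisfy $|U\cap N'(u)\sm N'(u')|=\Omega(p^{0.99})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Starting from $V(G)$, we repeatedly split rows in two, as in~\cite{A}. The \emph{density} of a set $T$ in a row $U$ of width $m$ is $|T\cap U|/m$. The estimates below show inductively that the density of a live test stays within $o(1)$ of its initial value $|T|/n$. So at all times each live test has at most $m$ vertices in $U$, each vertex of $U$ lies in $O(m^2)$ live tests, and $|V_i\cap L\cap U|\le m/4$.

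\nib{Stage 1: down to width $n_0$.} Let $U$ have width $m=jn_0$ with $j\ge2$, and put $\alpha=\lfloor j/2\rfloor/j$. We choose a row $U_1\sub U$ of width $\alpha m$. First put each link of $U$ into $U_1$ independently with probability $\alpha$. By the local lemma we can arrange that $|T\cap L\cap U_1|=\alpha|T\cap L\cap U|\pm m^{0.6}$ for all live tests $T$. Then, independently for each $i$, complete $U_1\cap V_i$ with a uniformly random subset of $U\cap V_i\sm L$ of the required size. Each such vertex is chosen with probability $\alpha+O(m^{-0.4})$. A second application of the local lemma gives $|T\cap U_1|=\alpha|T\cap U|+O(m^{0.6})$ for all live $T$.

So passing to $U_1$ or $U\sm U_1$ changes densities by $O(m^{-0.4})$. The widths decrease geometrically, so the total change is $O(n_0^{-0.4})=O(p^{-0.8})$.

Now put each vertex independently into $X$ with probability $p^{-0.4}$, into $Y$ with probability $p^{-0.48}$, and otherwise into neither. By the local lemma we can arrange that, in each row and for each live test $T$, the densities of $T\cap X$ and $T\cap Y$ are within $O(p^{-0.8})$ of $p^{-0.4}|T|/n$ and $p^{-0.48}|T|/n$.

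\nib{Stage 2: down to width $p-1$.} This takes $O(\log p)$ rounds of halving. In a row $U$ of width $m$ we follow the five families of sets in the table, restricted to owners in $U$. The middle column bounds the number $m_j$ of sets in family $j$ which contain a given vertex of $U$. These bounds hold because the control of the first family ensures that every vertex of $U$ has $O(p^{-0.4}m)$ neighbours in $X\cap U$ and $O(p^{-0.48}m)$ neighbours in $Y\cap U$.
\begin{center}\small
\begin{tabular}{lll}
family & $m_j$ & total change\\ \hline
$T$, $T\cap X$, $T\cap Y$ for tests $T$ with at most one owner & $O(m)$ & $O(p^{-0.5})$\\
$N(v)$ for $v\in X$ & $O(p^{-0.4}m)$ & $O(p^{-0.7})$\\
$N(v)$ for $v\in Y$, and tests with no owner & $O(p^{-0.48}m)$ & $O(p^{-0.74})$\\
$N'(u)\cap N'(u')$ for $u,u'\in X$ & $O(p^{-0.8}m^2)$ & $O(p^{-0.4}\log p)$\\
$F(z,u)\cap X$ for $z\in Y$, $u\in X$ & $O(p^{-0.88}m^2)$ & $O(p^{-0.44}\log p)$
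\end{tabular}
\end{center}

Pair up the vertices of each $U\cap V_i$ so that no pair has two vertices of $L$. The pairs and links form components with at most four vertices. Each component has two opposite signings in which paired vertices disagree and linked vertices agree. Fix one of them, and form a vector with a coordinate for each set in each family $j$, equal to the sum of the signs in that set divided by $\sqrt{m_j}$. This vector has norm $O(1)$. So Theorem~\ref{komlos} splits $U$ into two rows of width $m/2$ in such a way that densities in family $j$ change by $O(\sqrt{m_j}/m)$. Summing over the rounds gives the last column of the table.

Since $(p-1)/n=h/\Delta$, the first three families give (R1)--(R3). By the fifth family and Lemma~\ref{core}, $|F(z,u)\cap X\cap U|\ge p^{-0.4}\gamma h-O(p^{0.56}\log p)$. By the first and fourth, each $u'$ in this set has $|U\cap N'(u)\sm N'(u')|\ge\gamma h-O(p^{0.6}\log p)$. This gives (R4).
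\end{proof}

\section{Removing dense pieces}\label{sec:pieces}

In this section and the next we fix a row $U$ from Lemma~\ref{split}. We replace the pieces, the fringes, $X$ and $Y$ by their intersections with $U$. All degrees in $G[U]$ are at most $h+p^{0.51}\le0.51p$, and every near-clique and every side has between $0.49p$ and $0.51p$ vertices.

Call a piece \emph{removable} if the following holds for every induced subgraph $H$ of $G[U]$ containing the piece, and its fringe if it is a block: if deleting the vertices of the piece from $H$ leaves a good graph, then $H$ is good. We show that all pieces other than poor blocks are removable.

\begin{lemma}\label{clique}
Every near-clique $Q$ is removable.
\end{lemma}

\begin{proof}
By (R2), each vertex of $Q$ has at most $p/100$ neighbours outside $Q$. Suppose that $H$ is not good, and add edges to make $Q$ a clique. Let $s=\lfloor p/10\rfloor$ and $b=s+\lfloor p/100\rfloor$. Choose disjoint pairs $S_1,\dots,S_s\sub Q$, with union $S$. Add new vertices $w_1,\dots,w_s$, and join both vertices of $S_i$ to $w_j$ whenever $i<j$. Add pendant edges until every vertex of $S$ has exactly $b$ neighbours outside $Q$. Call this graph $H^+$, and obtain $J$ by deleting the edges inside $Q$ which meet $S$. Then
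\[ \Alt_SP_{H^+}=\pm\prod_{u\in S,\ z\in Q\sm S}(x_u-x_z)\ \sum_{\pi\in\mathrm{Sym}(S)}\pi P_J \]
is null, with formal degree $|Q|+b-2s\le0.43p$ on $S$ and at most $0.52p$ on $Q\sm S$. By Lemma~\ref{rules}(ii), $\sum_\pi\pi P_J$ is null for the degree vector of $J$.

Identify each $S_j\cup\{w_j\}$ to one vertex, turning $J$ into a multigraph $J^*$. The term $\pi P_J$ vanishes if $\pi$ sends some vertex to a later pair. The other $2^s$ permutations preserve every pair, and each contributes $P_{J^*}$. As $p$ is odd, $J^*$ is not good. In $J^*$ the identified vertices have degree at most $2b+2s\le0.42p$, the vertices of $Q\sm S$ have degree at most $0.33p$, and all others have degree at most $0.51p$. So the edge rule deletes every edge outside $H-Q$, and $H-Q$ is not good.
\end{proof}

If $A$ and $B$ are completely joined, we say that $(A,B)$ can be \emph{cleared} if some sequence of moves deletes precisely the edges between $A$ and $B$.

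\begin{lemma}\label{local}
Let $H$ have maximum degree at most $0.51p$, and let $A,B$ be completely joined sets of size at least $0.48p$. Consider a system with a single switch $S\sub A$, where $|S|\le p/100$ and $|W(u)|\le1$ for all $u\in S$. Suppose that every target lies outside $A\cup B$ and has at least $0.3p$ neighbours in $A$, and that $(A,B)$ can be cleared. If deleting $A$, $B$ and the targets from $H$ leaves a good graph, then $H$ is good.
\end{lemma}

\begin{proof}
After clearing, degrees in $A\cup B$ are at most $0.03p$. Use (M1) to delete the edges between $A\sm S$ and the targets, which then have degree at most $0.22p$. Each cell is independent and has load at most $0.26p$. After identification, every vertex arising from $A$, $B$ or a target has degree at most $0.25p$, so the edge rule deletes all its edges. Now apply Lemma~\ref{switch}.
\end{proof}

\begin{lemma}\label{loose}
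Every loose pair $(A,B)$ is removable.
\end{lemma}

\begin{proof}
Let $\xi=\lceil5\eta p\rceil$ and $s=5\xi$. By (R1) and (R2), both sides have size at most $p/2+\xi$, and each of their vertices has at most $\xi$ neighbours outside the opposite side. Since $\eta=o(\lambda)$, the pair contains $s$ links $a_jb_j$, with $a_j\in A$ and $b_j\in B$. Add all missing edges between $A$ and $B$ except for these $s$ links. It suffices to show that the new graph is good. Its degrees are at most $p/2+2\xi$.

Let $S$ consist of $s$ vertices of $A\sm\{a_1,\dots,a_s\}$ with no targets, followed by $a_1,\dots,a_s$ with $W(a_j)=\{b_j\}$. Then $r_i=s$ for $i\le s$, so $\wt(S)\le p/2+2\xi-s$. Let $B'=B\sm\{b_1,\dots,b_s\}$. We can apply (M2) to every vertex of $B'$. These vertices then have degree at most $p/2+2\xi-2s$, so (M1) deletes their other edges to $A$. Thus Lemma~\ref{local} applies to $(A,B')$.
\end{proof}

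For blocks we need the more accurate degree bound on $Y$. Put $g=\lceil10^{-4}\kappa\rceil$. A switch $S\sub A$ in a block $(A,B)$ is \emph{standard} if its first $g+\lceil3p^{0.51}\rceil$ vertices lie in $Y$, and for each $i\le g$ we have $r_i\ge g$ or $d(u_i)\le h-g$.

\begin{lemma}\label{clear}
Consider a switch system in an induced subgraph of $G[U]$ containing a block $(A,B)$. If the frozen vertices of $A\cup B$ form a standard switch, then $(A,B)$ can be cleared.
\end{lemma}

\begin{proof}
Let $S$ be the switch. Using (R3) for its first $g+\lceil3p^{0.51}\rceil$ vertices, and the bound $h+p^{0.51}$ for the rest, we get $\wt(S)\le h-g+O(p^{0.26})$. So for $z\in B\cap Y$, (R3) and \eqref{eq:h} give
\[ d(z)+\wt(S)\le p+2\cdot10^{-5}\kappa-g+O(p^{0.26})\le p-1. \]
Apply (M2) to all these vertices. By (R2) there are $\Omega(p^{0.52})$ of them, so now $\wt(S)\le h-\Omega(p^{0.52})$, and (M2) applies to the rest of $B$. After this, degrees in $B$ are at most $h-2p^{0.51}$, so (M1) deletes the edges between $B$ and $A\sm S$.
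\end{proof}

\begin{lemma}\label{rich}
Every rich block $(A,B)$ is removable.
\end{lemma}

\begin{proof}
By (R1) the block has at least $\delta h/200-O(p^{0.26})\ge4g$ links in $U$. Choose $4g$ of them, say $a_jw_j$, with $a_j\in A$ and $w_j$ in the fringe. By (R2), each $w_j$ has at least $0.3p$ neighbours in $A$, and is adjacent to at least three fifths of the $\Omega(p^{0.52})$ vertices of $A\cap Y$. So at least a third of $A\cap Y$ is adjacent to $g$ or more of the $w_j$. Form $S$ from $g$ such vertices and $\lceil3p^{0.51}\rceil$ further vertices of $A\cap Y$, all different from the $a_j$, followed by the $a_j$. Put $W(a_j)=\{w_j\}$, and give the other vertices no targets. This switch is standard, so Lemmas~\ref{clear} and~\ref{local} apply.
\end{proof}

\section{Poor blocks and the core}\label{sec:rest}

Let $H$ be obtained from $G[U]$ by deleting all near-cliques, loose pairs and rich blocks. It consists of the poor blocks, the light vertices of $U$, and the set $V'=V(G')\cap U$. Here the degree of a target need not fall until long after its switch has been used. We therefore treat all of $H$ with one switch system.

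\begin{lemma}\label{rest}
The graph $H$ is good.
\end{lemma}

\begin{proof}
Neighbourhoods now refer to $H$. For a poor block $(A,B)$ with fringe $C$, let $t=h-|B|$, and define the \emph{cost} of the block to be $t+p^{0.51}$. Each vertex of $A$ has at most this many neighbours outside $B$. By (R1) we have $\kappa/3\le t\le\lambda p$ and $|C|\le\kappa/19$. For $u\in A$ put $E(u)=N(u)\sm(B\cup C)$, and call $u$ \emph{full} if $|E(u)|\ge t/2$. If $u$ is not full then
\begin{equation}\label{eq:notfull}
d(u)\le h-t/2+\kappa/19\le h-g.
\end{equation}
By (R2) and the definition of the fringe, every vertex of $E(u)$ has at least $0.15p$ non-neighbours in $A$.

\nib{Step 1: reserving vertices.} Put each vertex of $H$ independently into at most one of three sets $W_1$, $W_2$ and $R$, with probabilities $1/5$, $1/5$ and $p^{-0.4}$. Let $X'$ and $Y'$ consist of the vertices of $X$ and $Y$ which lie in none of them. Put each vertex of $Y'$ into a set $Z$ with probability $p^{-0.25}$. By (R2), (R4) and the local lemma, we may assume the following.
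\begin{enumerate}[({A}1)]
\item Every vertex has $O(p^{0.6})$ neighbours in $X'\cup Y'\cup R$, has $O(p^{0.27})$ neighbours in $Z$, and has at most $p/8$ neighbours in $W_2$.
\item Every vertex of $V'$ has $\Omega(p^{0.6})$ neighbours in $X'\cap V'$, has $\Omega(p^{0.52})$ in $Y'\cap V'$, and has $\Omega(p^{0.27})$ in $Z\cap V'$.
\item Say that $u'$ is \emph{far from} $u$ if $|W_2\cap N(u)\sm N(u')|\ge p^{0.98}$. If $z\in Z\cap V'$ and $u\in X'\cap V'$ are adjacent, then $\Omega(p^{0.59})$ neighbours of $z$ in $X'\cap V'$ are far from $u$.
\item In every poor block, $|A\cap Z|=\Omega(p^{0.27})$ and $|A\cap Y'|=\Omega(p^{0.52})$, and each full vertex $u$ has $|E(u)\cap W_1|\ge t/20$.
\item In every poor block, each $u\in A$ has at most $2p^{-0.4}(t+p^{0.51})$ neighbours in $R\sm B$, and each vertex of $E(u)$ has at least $p^{0.6}/10$ non-neighbours in $A\cap R$.
\end{enumerate}
All frozen vertices will be chosen from $X'\cup Y'\cup R$, and all targets from $W_1\cup W_2$.

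\nib{Step 2: switches in poor blocks.} In each poor block choose $g$ vertices of $A\cap Z$. Each of these which is full selects a uniformly random $g$-subset of $E(u)\cap W_1$. We then say that the block \emph{uses} the selected vertices.

Consider the total cost of the blocks which use a given $w\in W_1$. By (A1), only $O(p^{0.27})$ vertices can select $w$. Each does so with probability at most $20g/t$, and then contributes at most $t+p^{0.51}\le2\lambda p$. So the sum of the contributions has mean $O(p^{0.78})$, and exceeds $p/100$ with probability $\exp(-\Omega(1/\lambda))$. By the local lemma we may assume that
\begin{equation}\label{eq:cost}
\text{the blocks using any given vertex have total cost at most $p/100$.}
\end{equation}

For each poor block $(A,B)$ and each $w$ that it uses, we now choose a \emph{partner} $u'\in A\cap R$ for $w$, and set $W(u')=\{w\}$. We do this greedily, keeping all partners distinct and keeping $w$ and its partners independent. To see that this is possible, note that by (A5) there are at least $p^{0.6}/10$ non-neighbours of $w$ in $A\cap R$. By (A5) and \eqref{eq:cost}, at most $p^{0.6}/50$ of them are adjacent to an earlier partner of $w$. At most $g^2=O(p^{0.53})$ have been chosen already.

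The switch of the block consists of the $g$ vertices chosen first, then $\lceil3p^{0.51}\rceil$ further vertices of $A\cap Y'$, and then the partners in $A$. Only the partners have targets. The switch has size $O(p^{0.53})$, and it is standard by the choice of targets and \eqref{eq:notfull}.

\nib{Step 3: switches in the core.} Each vertex of $X'\cap V'$ picks a uniformly random neighbour in $Z\cap V'$. Let $S_z$ be the set of vertices which pick $z$, in any order. A given neighbour is picked with probability $\Omega(p^{-0.27})$. So by (A3) and the local lemma we may assume that, whenever $z\in Z\cap V'$ and $u\in X'\cap V'$ are adjacent, $S_z$ contains $\Omega(p^{0.32})$ vertices far from $u$. In particular $|S_z|=\Omega(p^{0.32})$. Also $|S_z|=O(p^{0.6})$ by (A1). The sets $S_z$ are our remaining switches.

Let $q=\lceil p^{0.31}\rceil$. For each $S_z=(u_1,u_2,\dots)$ and each $i\le q$, choose $q$ indices $j>q$ such that $u_j$ is far from $u_i$. Call each resulting pair $(u_i,u_j)$ a \emph{request}, and call the vertices of $W_2\cap N(u_i)\sm N(u_j)$ its \emph{candidates}. A request has at least $p^{0.98}$ candidates, whereas by (A1) a vertex is a candidate for only $O(p^{0.6}q)=O(p^{0.91})$ requests. By Hall's theorem we can assign distinct candidates to all the requests. Let $W(u_j)$ consist of the vertices assigned to requests with second entry $u_j$. Then $|W(u_j)|\le q$, and $r_i\ge q$ for $i\le q$. Hence (R3) gives
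\begin{equation}\label{eq:weight}
\wt(S_z)\le h+O(p^{0.3})-q.
\end{equation}

\nib{Step 4: the moves.} First clear every poor block by Lemma~\ref{clear}. The vertices of these blocks then have degree at most $0.03p$, so (M1) deletes all edges between unfrozen vertices which meet a block. Next take the light vertices, none of which is frozen, in their order of removal. When we reach $v$, its remaining neighbours are frozen or lie in $N^+(v)$. So its degree is at most $(1-\gamma)h+O(p^{0.6})$, and (M1) deletes all its edges to unfrozen vertices.

We now turn to $V'$, in which the unfrozen vertices are those outside $X'$. Write $Z_0=Z\cap V'$ and $Y_0=Y'\cap V'$. Recall that all degrees are at most $p/2+O(p^{0.51})$, and that degrees in $Y_0$ are at most $p/2+O(p^{0.265})$. We make the following moves in order, using (A2) for the last three.
\begin{enumerate}[(a)]
\item By \eqref{eq:weight}, we can apply (M2) to $z$ and $S_z$ for each $z\in Z_0$.
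\item Each vertex of $Z_0$ has now lost $\Omega(p^{0.32})$ edges. So (M1) deletes all edges inside $Y_0$ which meet $Z_0$.
\item Each vertex of $Y_0$ has now lost $\Omega(p^{0.27})$ edges. So (M1) deletes all edges inside $Y_0$.
\item Each vertex of $Y_0$ has now lost $\Omega(p^{0.52})$ edges. So (M1) deletes all edges from $Y_0$ to unfrozen vertices.
\item Each unfrozen vertex of $V'$ has now lost $\Omega(p^{0.52})$ edges. So (M1) deletes all remaining edges between unfrozen vertices.
\end{enumerate}
Let $J$ be the resulting graph. Every edge of $J$ has a frozen end, so unfrozen vertices have degree $O(p^{0.6})$ in $J$.

\nib{Step 5: the cells.} Every cell is independent in $J$, by Steps 2 and 4. In $J$, the weight of the switch of a block and the degrees of its vertices are at most the cost of the block. A vertex of $W_1$ has $O(p^{0.27})$ partners. So by \eqref{eq:cost}, each cell from Step 2 has load and total degree at most $p/100+O(p^{0.8})$. A cell from Step 3 has one frozen vertex and at most $q$ targets, so it has load and total degree at most $p/2+O(p^{0.91})$. By Lemma~\ref{switch}, it remains to show that $J^*$ is good.

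Apart from the cells of Step 3, every vertex of $J^*$ has degree at most $p/50$. The edge rule deletes all edges at these vertices. An edge which survives had both its ends in $X'\cup W_2$. So by (A1) every degree is now at most $p/8+O(p^{0.91})$, and the edge rule deletes all remaining edges.
\end{proof}

\section{Completing the proof of Theorem~\ref{main}}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{tech}]
Take the rows given by Lemma~\ref{split}, and let $U$ be one of them. Start from the good graph of Lemma~\ref{rest}, which contains all the fringes, and restore the near-cliques, loose pairs and rich blocks one at a time. By Lemmas~\ref{clique}, \ref{loose} and~\ref{rich}, $G[U]$ is good. By Theorem~\ref{colour}, $U$ is a union of $p-1$ disjoint independent transversals. Taking these for all rows gives a strong colouring of $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
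Let $\delta_0>0$ be a small absolute constant. Put $\Delta'=\Delta+\lceil\Delta^{4/5}\rceil$ and $\delta'=\min(\delta_0,\,1-\beta(G)/\Delta')$. Then $\delta'\ge\Delta^{-1/5}/2$ for large $\Delta$. By Bertrand's postulate there is a prime $p$ for which $\delta=p^{-0.735}$ lies between $\delta'/2$ and $\delta'$. This prime is large enough for Theorem~\ref{tech} if $\delta_0$ is small enough. Moreover, $p^3=O(\Delta^{0.82})$, so $p^3\le\Delta'$, and $\beta(G)\le(1-\delta)\Delta'$. Hence Theorem~\ref{tech} applies with $\Delta'$ in place of $\Delta$. As $\delta\Delta'\ge\delta_0(\Delta-\beta(G))/2$, we have
\[ (2-10^{-5}\delta)\Delta'\le2\Delta-c\,(\Delta-\beta(G))+3\Delta^{4/5} \]
with $c=10^{-5}\delta_0/2$, as required.
\end{proof}

\section{Concluding remarks}

We have not tried to optimise $c$ or the exponent $4/5$. Stars show that $c\le1$, and it would be interesting to know the best value. It is natural to ask whether $\chi_s(G)\le\lceil2\Delta-c(\Delta-\beta(G))\rceil$ holds for some $c>0$ with no error term. This would contain the strong colouring conjecture. The edge rule and Theorem~\ref{colour} give the bound $2\Delta$ at once when $2\Delta+1$ is prime. For other $\Delta$, our method would require rows which divide every nearly complete $K_{\Delta,\Delta}$ in exact proportion, while still dividing all neighbourhoods evenly. Lemma~\ref{split} does not provide this.

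\end{document}
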